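\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Isolated Singularities of Positive Solutions of the Lane--Emden System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the theorems of Gidas--Spruck and Caffarelli--Gidas--Spruck on isolated singularities to the system
$$-\Delta u=v^p,\qquad -\Delta v=u^q\qquad\text{in } B_1\setminus\{0\}.$$
Every singular positive solution is asymptotic to the explicit homogeneous solution if $(p,q)$ lies strictly between the Serrin curve and the critical hyperbola, and to a single Delaunay solution if $(p,q)$ lies on the hyperbola. Above the hyperbola, radial entire solutions are asymptotic to the homogeneous one at infinity. This answers a question of Bidaut-V\'eron and Giacomini.
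\end{abstract}

\section{Introduction and Main results}
This paper is concerned with the behavior near the origin of positive classical solutions of the Lane--Emden system
\begin{equation}\label{LE}
-\Delta u=v^p,\qquad -\Delta v=u^q
\end{equation}
in $B_1\setminus\{0\}\subset\R^n$, where $n\ge3$, $p,q>0$ and $pq>1$. Set
$$
N=n-2,\qquad \alpha=\frac{2(p+1)}{pq-1},\qquad \beta=\frac{2(q+1)}{pq-1},\qquad \delta=\alpha+\beta-N .
$$
Then $p\beta=\alpha+2$ and $q\alpha=\beta+2$. The number $\delta$ has the sign of $\frac1{p+1}+\frac1{q+1}-\frac{n-2}{n}$, so $\delta=0$ is the critical hyperbola and $\delta>0$ is the subcritical range. \emph{Throughout the paper we assume that $(p,q)$ lies above the Serrin curve}, that is,
$$\max\{\alpha,\beta\}<N .$$
This is automatic if $\delta\le0$. With $\mu=\alpha(N-\alpha)$ and $\nu=\beta(N-\beta)$, the system then has the homogeneous solution
\begin{equation}\label{hom}
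\big(A_1|x|^{-\alpha},\,A_2|x|^{-\beta}\big),\qquad A_1=(\mu\nu^p)^{\frac1{pq-1}},\quad A_2=(\nu\mu^q)^{\frac1{pq-1}} .
\end{equation}

Singularities below and on the Serrin curve are studied by Bidaut-V\'eron \cite{BV} and Ma--Zang \cite{MZ}. Above it, less is known. For $\delta>0$, the method of Pol\'a\v{c}ik--Quittner--Souplet \cite{PQS} reduces the upper bound
\begin{equation}\label{UB}
u(x)\le C|x|^{-\alpha},\qquad v(x)\le C|x|^{-\beta}
\end{equation}
to the Lane--Emden conjecture. That conjecture was proved for $n\le4$ in \cite{PQS,So}, and recently in all dimensions by OpenAI \cite{OAI}. To our knowledge the exact behavior has remained open for general $(p,q)$, even for radial solutions. Our first result determines it.

\begin{theorem}\label{T1}
Assume $\max\{\alpha,\beta\}<n-2<\alpha+\beta$, and let $(u,v)$ be a positive solution of \eqref{LE} in $B_1\setminus\{0\}$. If the singularity at $0$ is not removable, then
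\begin{equation}\label{lim}
\lim_{x\to0}|x|^{\alpha}u(x)=A_1,\qquad \lim_{x\to0}|x|^{\beta}v(x)=A_2 .
\end{equation}
\end{theorem}

For $\delta=0$, Guo--Hu--Peng--Yuan \cite{GHPY} classified the positive solutions in $\R^n$, and Huang--Jiang--Zhou--Zhou \cite{HJZZ} classified the singular positive solutions in $\R^n\setminus\{0\}$. The latter are radial, and $(|x|^\alpha u,|x|^\beta v)$ is constant or periodic in $\log|x|$. We call all of them, including \eqref{hom}, \emph{Delaunay solutions}. Our second result solves the local problem.

\begin{theorem}\label{T2}
Assume $\alpha+\beta=n-2$, and let $(u,v)$ be a positive solution of \eqref{LE} in $B_1\setminus\{0\}$. If the singularity at $0$ is not removable, then there are a Delaunay solution $(u_D,v_D)$ and $\eps>0$ such that
$$
u=u_D\big(1+O(|x|^\eps)\big),\qquad v=v_D\big(1+O(|x|^\eps)\big)\qquad\text{as }x\to0 .
$$
\end{theorem}

For $\delta<0$, Bidaut-V\'eron and Giacomini \cite{BVG} list as an open problem whether the radial entire solutions are asymptotic to \eqref{hom} at infinity. The answer is yes.

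\begin{theorem}\label{T3}
Assume $\alpha+\beta<n-2$. Let $(u,v)$ be a positive solution of \eqref{LE} in $\Omega\setminus\{0\}$, where $\Omega=B_1$ or $\R^n$. Suppose either that $(u,v)$ is radial, or that $\alpha+\beta>n-3$ and \eqref{UB} holds.
\begin{itemize}
\item[(i)] If $\Omega=B_1$ and the singularity is not removable, then \eqref{lim} holds.
\item[(ii)] If $\Omega=\R^n$ and $(u,v)$ is not \eqref{hom}, then the singularity is removable, and $(|x|^\alpha u,|x|^\beta v)\to(A_1,A_2)$ as $|x|\to\infty$.
\end{itemize}
\end{theorem}

For the single equation ($p=q$, $u=v$), these theorems go back to Gidas--Spruck \cite{GS}, Caffarelli--Gidas--Spruck \cite{CGS} (see also \cite{KMPS}) and Bidaut-V\'eron--V\'eron \cite{BVV}. For the biharmonic case $q=1$ see \cite{Ya}, \cite{FK,JX} and \cite{GG}, respectively.

We follow the scheme by which Yang and Zou \cite{YZ}, building on Ghergu--Kim--Shahgholian \cite{GKS}, treated $(-\Delta)^\sigma u=u^p$. In that scheme a symmetry theorem and a monotonicity formula together leave only one possible blow-up limit. Neither tool was available for \eqref{LE}. Moving spheres fail once $p$ or $q$ exceeds $\frac{n+2}{n-2}$, and the lack of a monotonicity formula is emphasized in \cite{DGH}. We apply the two tools in the opposite order, so that a monotonicity formula is needed only for radial solutions. Such a formula is found in Proposition \ref{mono}, and it is the main new ingredient. The symmetry theorem reads as follows.

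\begin{theorem}\label{T4}
Assume $\max\{\alpha,\beta\}<n-2$ and $\alpha+\beta>n-3$. Let $(u,v)$ be a positive solution of \eqref{LE} in $\R^n\setminus\{0\}$ satisfying \eqref{UB}. Then $u$ and $v$ are radial about a common point $x_0$. If $x_0\ne0$, the singularity at $0$ is removable.
\end{theorem}

Theorem \ref{T4} is proved in Section 2, and Section 3 contains the a priori estimates. Theorems \ref{T1} and \ref{T3} are proved in Section 4, and Theorem \ref{T2} in Section 5. The results taken from the recent preprints \cite{OAI,GHPY,HJZZ} are stated in Theorems \ref{KA}--\ref{KC}. Theorem \ref{T1} uses only Theorem \ref{KA}, and only to obtain \eqref{UB}. Theorem \ref{T2} uses Theorems \ref{KB} and \ref{KC}. Theorems \ref{T3} and \ref{T4} use none of them.

We write $\Gamma$ for the fundamental solution of $-\Delta$, and a bar for the mean over spheres centered at $0$. We often use
\begin{equation}\label{pow}
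\Gamma*|x|^{-s-2}=\frac{|x|^{-s}}{s(N-s)},\qquad 0<s<N .
\end{equation}

\section{Radial Symmetry}
We cut the superlevel sets of $u^q$ and $v^p$ into parallel intervals, and use the fact that two intervals attract each other in the direction of their midpoints. This comparison is the basis of \cite{OAI}, and it is used for critical entire solutions in \cite{GHPY}. It is an infinitesimal form of continuous Steiner symmetrization \cite{Br,CHVY}. Here we apply it to the total force exerted on the intervals whose midpoints lie beyond a hyperplane that avoids the singularity.

\medskip
\noindent{\it Proof of Theorem \ref{T4}.}
Put $f=u^q$ and $g=v^p$. By \eqref{UB} and \eqref{pow}, the function $u-\Gamma*g$ is harmonic in $\R^n\setminus\{0\}$ and is $O(|x|^{-\alpha})$. Since $0<\alpha<N$, it vanishes. Thus $u=\Gamma*g$, and likewise $v=\Gamma*f$.

Fix a direction, take it as the first axis, and write $x=(s,z)\in\R\times\R^{n-1}$. For $z\ne0$ and $h>0$ the set $\{s: f(s,z)>h\}$ is open and bounded. We call its components \emph{$f$-intervals}, and denote the midpoint of an interval $I$ by $c(I)$. Summing over the components and integrating in $dz\,dh$ defines a measure $\pi_f$ on the $f$-intervals. Define $g$-intervals and $\pi_g$ in the same way.

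Let $\lambda>0$. Let $f_+(x)$ be the measure of the set of $h\in(0,f(x))$ for which the $f$-interval of level $h$ containing $x$ has midpoint greater than $\lambda$. This function is measurable, since the endpoints of that interval are semicontinuous in $(x,h)$. Put $f_-=f-f_+$. By Fubini's theorem,
\begin{equation}\label{cake}
\int f_+w\,dx=\int_{\{c(I)>\lambda\}}\Big(\int_Iw(s,z)\,ds\Big)d\pi_f(I)\qquad\text{if } f_+w\in L^1 .
\end{equation}
The same formula holds for $f_-$ with $c(I)\le\lambda$. Define $g_\pm$ similarly, and set
$$
\cA(\phi,\psi)=-\iint\phi(x)\psi(y)\,\partial_1\Gamma(x-y)\,dx\,dy .
$$

{\it Claim 1.} $\cA(f_+,g_-)+\cA(g_+,f_-)=0$, and both integrals converge absolutely.

An interval contains its midpoint, so every level counted in $f_+$ is at most $\sup_{|y|\ge\lambda}f(y)$. Hence $f_+\le C_\lambda(1+|x|)^{-\beta-2}$, and
$$
\iint\frac{f_+(x)g(y)}{|x-y|^{n-1}}\,dx\,dy\le C\int(1+|x|)^{-\beta-2}|x|^{-\alpha-1}\,dx<\infty,
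$$
because $\alpha+2<n<\alpha+\beta+3$. The function $u$ takes the same value at the two ends of an $f$-interval. Therefore \eqref{cake} gives $\cA(f_+,g)=-\int f_+\partial_1u=0$. In the same way $\cA(g_+,f)=0$. We add these identities and use $\cA(f_+,g_+)=-\cA(g_+,f_+)$ to obtain Claim 1.

\smallskip
{\it Claim 2.} Either $f_+=g_+=0$ a.e., or $f_-=g_-=0$ a.e.

Let $I$ and $J$ be intervals on the lines $z\ne z'$, with $d=c(I)-c(J)>0$. The function $k(s)=\Gamma(s,z-z')$ is even, and $k'(s)<0$ for $s>0$. Let $T$ be the convolution of the indicator functions of $I-c(I)$ and $J-c(J)$. It is even, compactly supported and nonincreasing in $|s|$. Hence
$$
-\int_I\int_Jk'(s-s')\,ds'\,ds=\int_0^\infty|k'(s)|\,\big(T(s-d)-T(s+d)\big)\,ds>0 .
$$
By \eqref{cake}, $\cA(f_+,g_-)$ is the integral of this quantity over $\{c(I)>\lambda\ge c(J)\}$ with respect to $\pi_f\otimes\pi_g$. So $\cA(f_+,g_-)\ge0$, with equality only if $f_+=0$ a.e.\ or $g_-=0$ a.e. The analogous statement holds for $\cA(g_+,f_-)$. By Claim 1 both terms vanish. Since $f_++f_->0$ and $g_++g_->0$, Claim 2 follows.

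\smallskip
Consider the essential infimum and supremum of the midpoints of all $f$- and $g$-intervals. By Claim 2, no $\lambda>0$ lies strictly between them. Reversing the direction, we see that no $\lambda<0$ does either. So almost all midpoints are equal to one number $c$, and $u,v$ are symmetric about the hyperplane $\{s=c\}$.

Let $x_0$ be the centroid of a nonempty set $\{u>h\}$ with $h>0$. It lies on every hyperplane of symmetry. As the direction was arbitrary, $u$ and $v$ are radial about $x_0$. If $x_0\ne0$, the solution near $0$ is a reflection of the solution near $2x_0$, so it extends smoothly.
\hfill$\square$

\section{A Priori Estimates}
In this section $(u,v)$ is a positive solution of \eqref{LE} in $B_1\setminus\{0\}$, and $D_r=\{r/2<|x|<2r\}$.

\begin{lemma}\label{har}
Let $0<r\le1/8$.
\begin{itemize}
\item[(i)] With constants depending only on $n,p,q$, we have $\inf_{D_r}u\ge c\,\bar u(r)$ and $\bar u(\rho)\le C\bar u(r)$ for $r/2\le\rho\le2r$. The same holds for $v$. Moreover,
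\begin{equation}\label{means}
r^2\bar v(r)^p\le C\bar u(r),\qquad r^2\bar u(r)^q\le C\bar v(r),\qquad r^\alpha\bar u(r)+r^\beta\bar v(r)\le C .
\end{equation}
\item[(ii)] If \eqref{UB} holds in $B_{1/2}$, then $\sup_{D_r}u\le C\bar u(r)$ and $\sup_{D_r}v\le C\bar v(r)$, with $C$ independent of $r$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The mean $\bar u$ is a positive concave function of $s=r^{-N}\in(1,\infty)$. So $\bar u$ is nondecreasing in $s$ and $\bar u/(s-1)$ is nonincreasing. Thus the values of $\bar u$ on $[r/2,2r]$ are comparable, and the weak Harnack inequality gives $\inf_{D_r}u\ge c\,\bar u(r)$. The same applies to $v$. Comparison with a paraboloid in $B_{r/2}(x)$ gives $u(x)\ge cr^2\inf_{D_r}v^p$ for $|x|=r$. This proves the first inequality in \eqref{means}. The second is symmetric, and the third follows from these two because $pq>1$.

(ii) After rescaling, $r=1$ and $u\le C$ in $D_1$. If $B_{2\rho}(x)\subset D_1$, the mean value inequality and (i) give
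$$
u(x)\le C\rho^{-n}\bar u(1)+\rho^2\sup_{B_\rho(x)}v^p,\qquad
\sup_{B_\rho(x)}v\le C\rho^{-n}\bar v(1)+\rho^2\sup_{B_{2\rho}(x)}u^q .
$$
Let $l=n\max\{1,p\}$. Since $\bar v(1)^p\le C\bar u(1)$ and $u^{pq}\le Cu$, we obtain
$$u(x)\le C\rho^{-l}\bar u(1)+C\rho^2\sup_{B_{2\rho}(x)}u .$$
Take $\rho=\eta\dist(x,\partial D_1)$ with $\eta\le1/4$, and let $S=\sup_{D_1}\dist(\cdot,\partial D_1)^l u$. Then $S\le C\eta^{-l}\bar u(1)+C\eta^2S$, so $S\le C\bar u(1)$ if $\eta$ is fixed small. Scaling back, $u(x)\le C\bar u(|x|)$ near $0$, and (ii) follows from (i). The proof for $v$ is the same.
\end{proof}

In particular, radial solutions satisfy \eqref{UB} near $0$. By scaling, radial solutions in $\R^n\setminus\{0\}$ satisfy it everywhere.

By \cite{BL}, $u^q$ and $v^p$ are locally integrable in $B_1$, and \eqref{LE} holds in $B_1$ up to nonnegative Dirac masses at $0$. These masses vanish by \eqref{means}, since $\alpha,\beta<N$. Hence, for $\rho\le1/2$,
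\begin{equation}\label{rep}
u\le C_\rho+\Gamma*(v^p1_{B_\rho}),\qquad v\le C_\rho+\Gamma*(u^q1_{B_\rho})\qquad\text{in }B_\rho\setminus\{0\}.
\end{equation}

\begin{lemma}\label{rem}
If $|x|^\alpha u+|x|^\beta v\to0$ as $x\to0$, then the singularity is removable.
\end{lemma}

\begin{proof}
Fix $\eta>0$ such that $\alpha\pm\eta$ and $\beta\pm q\eta$ lie in $(0,N)$. For $\tau>0$ let
$$
\omega=\max\{|x|^\eta,\tau|x|^{-\eta}\},\qquad M=\sup_{B_\rho}\frac{|x|^\alpha u}{\omega}<\infty,\qquad \eps=\sup_{B_\rho}|x|^\beta v .
$$
Below, $C$ is independent of $\rho$ and $\tau$, and $C_\rho$ is independent of $\tau$. By \eqref{rep} and \eqref{pow}, $|x|^\beta v\le(C_\rho+CM^q)\,\omega^q$ in $B_\rho$. Therefore
$$|x|^{\alpha+2}v^p=(|x|^\beta v)^p\le\eps^{p-1/q}(C_\rho+CM)\,\omega .$$
Using \eqref{rep} again, we find $M\le C_\rho+C\eps^{p-1/q}M$. For small $\rho$ this gives $M\le C_\rho$. Letting $\tau\to0$, we get $u=O(|x|^{\eta-\alpha})$.

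Let $s_0<\alpha$ be the infimum of all $s>0$ with $u=O(|x|^{-s})$. Two applications of \eqref{rep} give
$$s_0\le\big(p(qs_0-2)^+-2\big)^+=\big(\alpha-pq(\alpha-s_0)\big)^+ .$$
Since $pq>1$, this forces $s_0=0$. By \eqref{rep}, first $v$ and then $u$ is bounded, and elliptic regularity finishes the proof.
\end{proof}

For the upper bound we need the following results on entire solutions. The linearization of \eqref{LE} at $(u,v)$ is
\begin{equation}\label{lin}
-\Delta\phi=pv^{p-1}\psi,\qquad-\Delta\psi=qu^{q-1}\phi .
\end{equation}

\begin{known}[\cite{OAI}; \cite{PQS,So} for $n\le4$]\label{KA}
If $\delta>0$, then \eqref{LE} has no positive solution in $\R^n$.
\end{known}

\begin{known}\label{KB}
Let $\delta=0$ and $p\ge q$, and let $(u_*,v_*)$ be a positive solution of \eqref{LE} in $\R^n$.
\begin{itemize}
\item[(i)] {\rm(\cite{GHPY,HV})} After a translation, $(u_*,v_*)$ is a radial ground state. At infinity, $u_*=|x|^{-N+o(1)}$ and $v_*=|x|^{-\kappa+o(1)}$, where $\kappa=\min\{N,qN-2\}$.
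\item[(ii)] {\rm(\cite{FKP})} The solutions of \eqref{lin} at $(u_*,v_*)$ in $\R^n$ that tend to zero at infinity are spanned by $(\partial_iu_*,\partial_iv_*)$, $1\le i\le n$, and $(x\cdot\nabla u_*+\alpha u_*,\,x\cdot\nabla v_*+\beta v_*)$.
\end{itemize}
\end{known}

\begin{proposition}\label{upper}
If $\delta\ge0$, then \eqref{UB} holds in $B_{1/2}\setminus\{0\}$.
\end{proposition}

Step 1 below is the argument of \cite{PQS}. The idea of excluding a ground state limit by nondegeneracy comes from the isolation theorems of \cite{GHPY,HJZZ}. Those rest on integral identities over $\R^n$, which we replace by a barrier.

\begin{proof}
{\it Step 1. Blow-up.} Let $W=u^{1/\alpha}+v^{1/\beta}$, and suppose that $|x_k|W(x_k)\to\infty$ for some $x_k\to0$. Let $y_k$ maximize $(|x_k|/2-|x-x_k|)W(x)$ over $|x-x_k|\le|x_k|/2$. Put $\rho_k=1/W(y_k)$ and
$$u_k(y)=\rho_k^\alpha u(y_k+\rho_ky),\qquad v_k(y)=\rho_k^\beta v(y_k+\rho_ky).$$
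Then $y_k\to0$ and $\rho_k/|y_k|\to0$. The function $u_k^{1/\alpha}+v_k^{1/\beta}$ equals $1$ at the origin and is at most $2$ on balls whose radii tend to infinity. A subsequence converges in $C^2_{loc}(\R^n)$ to a solution $(u_*,v_*)$, which is positive by the strong maximum principle. If $\delta>0$, this contradicts Theorem \ref{KA}.

Now let $\delta=0$. We may assume $p\ge q$, so that $p\ge\frac{n+2}{n-2}$. At its center, $u_*$ has the nondegenerate Hessian $-\frac1nv_*^p\,\mathrm{Id}$, so $u_k$ has critical points converging to that center. Moving $y_k$ by $O(\rho_k)$ and multiplying $\rho_k$ by $1+o(1)$, we may assume that the center is $0$, and that $\phi_k=u_*-u_k$ and $\psi_k=v_*-v_k$ satisfy
\begin{equation}\label{gauge}
\phi_k(0)=0,\qquad\nabla\phi_k(0)=0 .
\end{equation}

{\it Step 2. A one-sided bound.} From $qN-2=\beta+q(N-\alpha)$ and $pN\ge n+2$ we get $\kappa>\beta$ and $p\kappa>n$. Let $w_1=|y|^{\eta-N}$ and $w_2=|y|^{2\eta-\kappa}$, with $\eta>0$ small. By Theorem \ref{KB}(i) there is $R$ such that
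$$
pv_*^{p-1}w_2\le-\tfrac12\Delta w_1,\qquad pu_*^{q-1}w_1\le-\tfrac12\Delta w_2\qquad\text{for }|y|\ge R .
$$
Since $1-s^q\le1-s^p\le p(1-s)$ on $[0,1]$, we also have
$$-\Delta\phi_k\le pv_*^{p-1}\psi_k^+,\qquad-\Delta\psi_k\le pu_*^{q-1}\phi_k^+ .$$
On the sphere $|y|=1/(4\rho_k)$ we have $u_k\ge c\rho_k^\alpha$ and $v_k\ge c\rho_k^\beta$. As $N>\alpha$ and $\kappa>\beta$, both $\phi_k$ and $\psi_k$ are negative there for large $k$. Put $\Omega_k=\{R<|y|<1/(4\rho_k)\}\setminus\{-y_k/\rho_k\}$ and
$$
\eps_k=\max_{|y|\le R}(|\phi_k|+|\psi_k|),\qquad
\tau_k=\sup_{\Omega_k}\max\{\phi_k^+/w_1,\ \psi_k^+/w_2\}<\infty .
$$
For a suitable $C=C(R)$, the functions $\phi_k-(\tau_k/2+C\eps_k)w_1$ and $\psi_k-(\tau_k/2+C\eps_k)w_2$ are nonpositive on both boundary spheres. In $\Omega_k$ they are subharmonic and bounded above, so the puncture does not affect the maximum principle. Hence $\tau_k\le\tau_k/2+C\eps_k$, that is,
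\begin{equation}\label{oneside}
\phi_k\le2C\eps_kw_1,\qquad\psi_k\le2C\eps_kw_2\qquad\text{in }\Omega_k .
\end{equation}
If $\eps_k=0$, then $\phi_k$ is nonpositive and subharmonic in the punctured ball of radius $1/(4\rho_k)$, and it vanishes at $0$. It then vanishes identically, although it is negative on the outer sphere. So $\eps_k>0$.

{\it Step 3. Linearization.} On each fixed ball, for large $k$, the pair $(\phi_k,\psi_k)/\eps_k$ solves a system of the form \eqref{lin} whose positive coefficients converge to $pv_*^{p-1}$ and $qu_*^{q-1}$. By \eqref{oneside} both components are bounded above, so their Laplacians are bounded below. The mean value inequality at $0$ then bounds them in $L^1_{loc}$. By elliptic estimates, a subsequence converges in $C^1_{loc}(\R^n)$ to a solution $(\phi,\psi)\ne(0,0)$ of \eqref{lin} at $(u_*,v_*)$. The function $\phi$ satisfies \eqref{gauge}, and $\phi^+,\psi^+\to0$ at infinity.

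The means $\bar\phi,\bar\psi$ solve the radial form of \eqref{lin}, with $\bar\phi(0)=0$. If $\bar\psi(0)>0$, integration shows that $\bar\phi$ decreases and $\bar\psi$ increases for all $r>0$. If $\bar\psi(0)<0$, then $\bar\phi$ strictly increases. Both contradict $\phi^+,\psi^+\to0$. So $\bar\psi(0)=0$, and $\bar\phi\equiv\bar\psi\equiv0$ by uniqueness.

Consequently the means of $|\phi|$ and $|\psi|$ are twice those of $\phi^+$ and $\psi^+$, and they tend to zero. The projection of $(\phi,\psi)$ onto the spherical harmonics of any fixed degree is therefore an entire solution of \eqref{lin} tending to zero, and it satisfies \eqref{gauge}. By Theorem \ref{KB}(ii) it vanishes, since $u_*(0)>0$ and $D^2u_*(0)$ is invertible. Thus $(\phi,\psi)=(0,0)$, a contradiction.
\end{proof}

\section{Asymptotic Behavior off the Critical Hyperbola}
Let $t=\log r$, $U(t,\theta)=r^\alpha u(r\theta)$ and $V(t,\theta)=r^\beta v(r\theta)$, where $\theta\in S^{n-1}$. Then \eqref{LE} becomes
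\begin{equation}\label{cyl}
\begin{aligned}
U_{tt}+\Delta_\theta U&=(2\alpha-N)U_t+\mu U-V^p,\\
V_{tt}+\Delta_\theta V&=(2\beta-N)V_t+\nu V-U^q .
\end{aligned}
\end{equation}
Consider first a positive radial solution in $\R^n\setminus\{0\}$. By Lemma \ref{har} and \eqref{cyl}, $U,V$ and their first two derivatives are bounded on $\R$. The usual energy is
$$
H=U'V'+\frac{U^{q+1}}{q+1}+\frac{V^{p+1}}{p+1}-\nu UV .
$$
Since $\mu-\nu=\delta(\beta-\alpha)$, it satisfies
\begin{equation}\label{Hprime}
H'=\delta\,V'\big(2U'+(\beta-\alpha)U\big),
\end{equation}
and the right side has no evident sign. To correct $H$, put
$$P=\alpha U-U',\qquad Q=(N-\alpha)U+U' .$$
Then $P'=V^p-(N-\alpha)P$ and $Q'=\alpha Q-V^p$. As $P$ and $Q$ are bounded,
\begin{equation}\label{PQ}
P=\int_0^\infty e^{-(N-\alpha)s}V^p(t-s)\,ds>0,\qquad Q=\int_0^\infty e^{-\alpha s}V^p(t+s)\,ds>0 .
\end{equation}
We set $Y=((N-\alpha)P)^{1/p}$ and $Z=(\alpha Q)^{1/p}$. With the positive constants $J_1=2N-\alpha-\beta$ and $J_2=\alpha+\beta$, we define
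$$
E=H+\frac\delta N\Big[J_1P\Big(V-\frac p{p+1}Y\Big)-J_2Q\Big(V-\frac p{p+1}Z\Big)\Big].
$$
The correction was suggested by the multipliers that Zames and Falb \cite{ZF} use for monotone nonlinearities in control theory.

\begin{proposition}\label{mono}
For every positive radial solution of \eqref{LE} in $\R^n\setminus\{0\}$,
$$
\frac{dE}{dt}=\frac\delta N\Big[J_1(V-Y)(V^p-Y^p)+J_2(V-Z)(V^p-Z^p)\Big].
$$
Thus $\delta E$ is nondecreasing. If $\delta\ne0$ and $E$ is constant, then $(U,V)\equiv(A_1,A_2)$. The value of $E$ on this solution is
$$E_*=-\frac{2\nu A_1A_2}{\alpha+\beta+2}<0 .$$
\end{proposition}

\begin{proof}
We have $J_2Q-J_1P=N(2U'+(\beta-\alpha)U)$. So \eqref{Hprime} reads $H'=\frac\delta NV'(J_2Q-J_1P)$. Also $\frac p{p+1}(PY)'=YP'$ and $\frac p{p+1}(QZ)'=ZQ'$. When $E$ is differentiated, the terms containing $V'$ cancel, and
$$E'=\frac\delta N\big[J_1(V-Y)P'-J_2(V-Z)Q'\big].$$
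The formula follows from $P'=V^p-Y^p$ and $Q'=Z^p-V^p$.

If $\delta\ne0$ and $E'\equiv0$, then $V=Y=Z$ and $P'=Q'=0$. So $U=(P+Q)/N$ and $V=Y$ are constant, and they equal $A_1$ and $A_2$. For this solution $A_1^{q+1}=\nu A_1A_2$ and $A_2^{p+1}=\mu A_1A_2$, while
$$E-H=\frac{\delta(\alpha-\beta)A_1A_2}{p+1}=\frac{(\nu-\mu)A_1A_2}{p+1}.$$
Hence $E=\nu A_1A_2\big(\frac1{p+1}+\frac1{q+1}-1\big)=E_*$.
\end{proof}

\begin{proposition}\label{radial}
Let $\delta\ne0$, and let $(u,v)$ be a positive radial solution of \eqref{LE} in $\R^n\setminus\{0\}$ other than \eqref{hom}. If $\delta>0$, then $(U,V)$ tends to $(A_1,A_2)$ as $t\to-\infty$ and to $(0,0)$ as $t\to+\infty$. If $\delta<0$, the two limits are interchanged.
\end{proposition}

\begin{proof}
The function $E$ is bounded, monotone and not constant. So the limits $E(\pm\infty)$ exist and are different. Let $t_k\to\pm\infty$. A subsequence of $(U,V)(t_k+\cdot)$ converges in $C^2_{loc}(\R)$ to a nonnegative solution with constant energy $E(\pm\infty)$. By the strong maximum principle this solution is zero or positive. In the first case $E(\pm\infty)=0$. In the second case it is $(A_1,A_2)$ by Proposition \ref{mono}, and $E(\pm\infty)=E_*$. Since $E_*<0$, the limit does not depend on the sequence, and the sign of $\delta$ decides which limit occurs at which end.
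\end{proof}

Suppose now that $(u,v)$ is a positive solution in $B_1\setminus\{0\}$ that satisfies \eqref{UB} near $0$. A \emph{blow-up limit} is a limit in $C^2_{loc}(\R^n\setminus\{0\})$ of
$$\big(\lambda_k^\alpha u(\lambda_kx),\ \lambda_k^\beta v(\lambda_kx)\big),\qquad\lambda_k\to0 .$$
By elliptic estimates, every sequence $\lambda_k\to0$ has a subsequence along which this limit exists. The limit satisfies \eqref{LE} and \eqref{UB} in $\R^n\setminus\{0\}$, and it is either $(0,0)$ or positive. Put $m(t)=\bar U(t)\bar V(t)$. As $t\to-\infty$, exactly one of the following occurs:
$$
\text{(a) }\ m\to0,\qquad\text{(b) }\ \liminf m=0<\limsup m,\qquad\text{(c) }\ \liminf m>0 .
$$
In case (a) every blow-up limit is zero, and the singularity is removable by Lemma \ref{rem}. In case (b), for each small $\eps>0$ there are intervals $I_k=[t_k^-,t_k^+]$ with
\begin{equation}\label{neck}
t_k^+\to-\infty,\qquad m(t_k^\pm)=\eps,\qquad m\le\eps\ \text{ on }I_k,\qquad\min_{I_k}m\to0 .
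\end{equation}
By Lemma \ref{har}(i), the lengths of these intervals tend to infinity.

\medskip
\noindent{\it Proof of Theorems \ref{T1} and \ref{T3}.}
We begin with the punctured ball. The bound \eqref{UB} holds near $0$ by Proposition \ref{upper}, by Lemma \ref{har}, or by assumption. Take a positive blow-up limit, and let $m_0$ be its function $m$. This limit is radial about some point $x_0$, either by Theorem \ref{T4} or because $(u,v)$ is radial. We apply Proposition \ref{radial} with center $x_0$. If $\delta>0$, the limit is singular at $x_0$, so $x_0=0$ and $m_0(-\infty)=A_1A_2$. If $\delta<0$, then $m_0(+\infty)=A_1A_2$, wherever $x_0$ lies.

Suppose that (b) holds, and take $\eps<A_1A_2$ in \eqref{neck}. If $\delta>0$, the scales $\lambda_k=e^{t_k^+}$ give a positive blow-up limit with $m_0\le\eps$ on $(-\infty,0]$. If $\delta<0$, the scales $\lambda_k=e^{t_k^-}$ give one with $m_0\le\eps$ on $[0,\infty)$. Both are impossible.

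So (c) holds at a non-removable singularity. Every blow-up limit then satisfies $\inf_\R m_0>0$. It is therefore singular at $0$, radial about $0$, and equal to \eqref{hom} by Proposition \ref{radial}. As the blow-up limit is unique, \eqref{lim} follows.

Finally, in Theorem \ref{T3}(ii) the solution is radial about some point, by assumption or by Theorem \ref{T4}. The conclusion follows from Proposition \ref{radial} and Lemma \ref{rem}.
\hfill$\square$

\section{Asymptotic Behavior on the Critical Hyperbola}
In this section $\delta=0$. Then $\mu=\nu=\alpha\beta$, and $E=H$ is constant on radial solutions. We use the following classification.

\begin{known}[\cite{HJZZ}]\label{KC}
Every positive solution of \eqref{LE} in $\R^n\setminus\{0\}$ with a non-removable singularity at $0$ is radial, and $(U,V)$ is constant or periodic. The value of $H$ determines $(U,V)$ up to translation in $t$.
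\end{known}

Let $(u,v)$ be a positive solution in $B_1\setminus\{0\}$ with a non-removable singularity. It satisfies \eqref{UB} near $0$ by Proposition \ref{upper}. For the lower bound we adapt the Pohozaev argument of \cite{KMPS}.

\begin{proposition}\label{lower}
There is $c>0$ such that $u\ge c|x|^{-\alpha}$ and $v\ge c|x|^{-\beta}$ near $0$.
\end{proposition}

\begin{proof}
By Lemma \ref{har}(i) it suffices to exclude case (b). By \eqref{cyl}, the quantity
$$
\mathcal H=\frac1{|S^{n-1}|}\int_{S^{n-1}}\Big(U_tV_t-\nabla_\theta U\cdot\nabla_\theta V-\alpha\beta UV+\frac{U^{q+1}}{q+1}+\frac{V^{p+1}}{p+1}\Big)d\theta
$$
does not depend on $t$. In case (b), let $t_k=\log r_k$ minimize $m$ on $I_k$. Then $m(t_k)\to0$ and $m'(t_k)=0$. The functions $\hat u_k(x)=u(r_kx)/\bar u(r_k)$ and $\hat v_k(x)=v(r_kx)/\bar v(r_k)$ solve
$$
-\Delta\hat u_k=a_k\hat v_k^p,\quad-\Delta\hat v_k=b_k\hat u_k^q,\qquad a_k=\frac{\bar V(t_k)^p}{\bar U(t_k)},\quad b_k=\frac{\bar U(t_k)^q}{\bar V(t_k)} .
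$$
By Lemma \ref{har}, the numbers $a_k,b_k$ are bounded, and $\hat u_k,\hat v_k$ are locally bounded above and away from zero. Along a subsequence, $(a_k,b_k)\to(a,b)$ and $(\hat u_k,\hat v_k)\to(\hat u,\hat v)$ in $C^2_{loc}(\R^n\setminus\{0\})$. Since $a_k^{q+1}b_k^{p+1}=m(t_k)^{pq-1}\to0$, we may assume by symmetry that $a=0$. Then $\hat u$ is positive and harmonic, so
$$\hat u=s|x|^{-N}+1-s\qquad\text{for some }s\in[0,1].$$

Let $j(r)=-r^{n-1}\frac{d}{dr}\overline{\hat v}(r)\ge0$. We have $j'=br^{n-1}\hat u^q$, and $m'(t_k)=0$ gives $j(1)=N(1-s)$. If $b>0$, then $j(1)>0$, so $s<1$. It follows that $j\ge cr^n$ for large $r$, which contradicts $\hat v>0$. Hence $b=0$ and $\hat v=(1-s)|x|^{-N}+s$.

Now evaluate $\mathcal H$ at $t_k$. After division by $m(t_k)$, the two power terms are $O(a_k+b_k)$. Therefore
$$
\frac{\mathcal H}{m(t_k)}\longrightarrow(\alpha-Ns)\big(\beta-N(1-s)\big)-\alpha\beta=-(\alpha-Ns)^2-\alpha\beta<0 .
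$$
But the sequence on the left is either identically zero or unbounded. This is a contradiction.
\end{proof}

Every blow-up limit is therefore a Delaunay solution. To single out one of them we prove exponential decay in $t$ by a compactness argument in the manner of Allard--Almgren \cite{AA}. It rests on the following elementary fact. If $w\ge0$ is bounded on $(-\infty,t_0]$ and is not $O(e^{\eps t})$ for any $\eps>0$, then there are $t_k\le t_0-2k$ such that
\begin{equation}\label{slow}
w(t_k)>0,\qquad w(t_k+s)\le2w(t_k)\quad\text{for }|s|\le k .
\end{equation}
Indeed, if no such point exists for some $k$, then $W(t)=\sup_{s\le t}w(s)$ satisfies $W(t)\le\frac12W(t+k)$ for $t\le t_0-2k$, and so it decays exponentially.

\begin{proposition}\label{asym}
There is $\eps>0$ such that $|U-\bar U|+|V-\bar V|=O(e^{\eps t})$ as $t\to-\infty$.
\end{proposition}

\begin{proof}
Let $X=x_i\partial_j-x_j\partial_i$ and $w(t)=\max_{|x|=e^t}(|x|^\alpha|Xu|+|x|^\beta|Xv|)$. By gradient estimates $w$ is bounded near $-\infty$. It suffices to show that it decays exponentially.

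If it does not, take $t_k$ as in \eqref{slow}, rescale $(Xu,Xv)$ with $\lambda_k=e^{t_k}$, and divide by $w(t_k)$. In the limit we obtain a nonzero solution of \eqref{lin} in $\R^n\setminus\{0\}$ at a Delaunay solution $(u_D,v_D)$. Its components have zero spherical means and are bounded by $2r^{-\alpha}$ and $2r^{-\beta}$. Let $\phi(r),\psi(r)$ be their coefficients with respect to a spherical harmonic with eigenvalue $\lambda\ge n-1$. With $L=-\Delta+(n-1)r^{-2}$, we have
$$
L\phi+\frac{\lambda-n+1}{r^2}\phi=pv_D^{p-1}\psi,\qquad L\psi+\frac{\lambda-n+1}{r^2}\psi=qu_D^{q-1}\phi .
$$
The pair $\phi_0=-u_D'$, $\psi_0=-v_D'$ solves this system with $\lambda=n-1$. By \eqref{PQ} and its analogue for $v_D$, the functions $r^{\alpha+1}\phi_0$ and $r^{\beta+1}\psi_0$ are positive and periodic in $t$.

For $\tau>0$, the functions $\xi=(\phi-\tau\phi_0)^+$ and $\eta=(\psi-\tau\psi_0)^+$ therefore vanish near $r=0$. By Kato's inequality,
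$$\sigma_1=pv_D^{p-1}\eta-L\xi,\qquad\sigma_2=qu_D^{q-1}\xi-L\eta$$
are nonnegative measures. Let $\chi$ be a standard cutoff function equal to $1$ in $B_R$ and supported in $B_{2R}$. When we integrate by parts, the terms without derivatives of $\chi$ cancel, and
$$
\begin{aligned}
\int\chi\psi_0\,d\sigma_1+\int\chi\phi_0\,d\sigma_2
&=\int\xi\,(2\nabla\chi\cdot\nabla\psi_0+\psi_0\Delta\chi)+\eta\,(2\nabla\chi\cdot\nabla\phi_0+\phi_0\Delta\chi)\\
&=O(R^{n-3-\alpha-\beta})=O(R^{-1}).
\end{aligned}
$$
So $\sigma_1=\sigma_2=0$. Then $(\xi,\eta)$ solves a linear system of ordinary differential equations and vanishes near $0$, so it is zero. Letting $\tau\to0$ gives $\phi,\psi\le0$. The same argument applies to $(-\phi,-\psi)$. Thus all coefficients vanish, a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{T2}.}
Write the radial form of \eqref{cyl} as $z'=F(z)$ in the variables $(U,U',V,V')$. The curve $z(t)=(\bar U,\bar U',\bar V,\bar V')$ stays, as $t\to-\infty$, in a compact subset of $\{U,V>0\}$, where $F$ and $H$ are smooth. By Proposition \ref{asym} and the identity $DH\cdot F=0$, there is a number $h$ such that
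\begin{equation}\label{pert}
z'=F(z)+O(e^{\eps t}),\qquad H(z(t))=h+O(e^{\eps t}).
\end{equation}
By Theorem \ref{KC}, $\dist(z(t),\gamma)\to0$, where $\gamma$ is the unique Delaunay orbit with energy $h$. It is a point or an embedded closed curve.

\smallskip
{\it Claim.} Let $z_*$ be a solution lying on $\gamma$, and let $\zeta'=DF(z_*)\zeta$. Assume that $\dist(\zeta(t),\R F(z_*(t)))$ is bounded on $\R$ and that $DH(z_*(0))\zeta(0)=0$. If $\gamma$ is a point, assume also that $D^2H(z_*)(\zeta(0),\zeta(0))=0$. Then $\zeta(0)\in\R F(z_*(0))$.

Suppose first that $\gamma$ is a point. Since $A_1^{q-1}A_2^{p-1}=\alpha^2\beta^2$, the eigenvalues of $DF(z_*)$ solve
$$(\alpha^2-\lambda^2)(\beta^2-\lambda^2)=pq\,\alpha^2\beta^2 .$$
As $pq>1$, they form a nonzero real pair and a nonzero imaginary pair. A bounded $\zeta\ne0$ thus runs through an ellipse centered at $0$. The quadratic form $D^2H(z_*)$ is conserved along $\zeta$, so it vanishes on the plane of this ellipse. But this form is positive definite in the variables $(U,V)$, again because $pq>1$, and so it has signature $(3,1)$. Such a form cannot vanish on a plane. Hence $\zeta=0$.

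Suppose next that $\gamma$ is a closed curve, and let $M$ be the monodromy matrix at $z_*(0)$. Solutions of the linearized equation correspond to radial solutions $(\phi,\psi)$ of \eqref{lin}. The conditions
$$
K_+:\ \phi,\ \phi_r,\ -\psi,\ -\psi_r\ge0,\qquad K_-:\ \phi,\ -\phi_r,\ -\psi,\ \psi_r\ge0
$$
define simplicial cones in $\zeta$-space that do not depend on $t$. We have
$$(r^{n-1}\phi_r)_r=-r^{n-1}pv_D^{p-1}\psi,\qquad(r^{n-1}\psi_r)_r=-r^{n-1}qu_D^{q-1}\phi .$$
So $K_+$ is preserved as $r$ increases, and a nonzero solution in $K_+$ has $\phi-\psi\ge c>0$ for large $r$. Likewise $K_-$ is preserved as $r$ decreases, and a nonzero solution in $K_-$ has $r^{n-1}(\psi_r-\phi_r)\ge c>0$ for small $r$. Since $0<\alpha,\beta<N$, the corresponding vectors in $\zeta$-space are unbounded as $t\to+\infty$ and as $t\to-\infty$, respectively.

By the Perron--Frobenius theorem, applied to $M$ on $K_+$ and to $M^{-1}$ on $K_-$, the matrix $M$ has eigenvectors $e_\pm$ with eigenvalues $\Lambda_+>1>\Lambda_->0$. The covector $DH(z_*(0))$ is invariant under $M$. It is nonzero, because the equilibrium is the only critical point of $H$ in $\{U,V>0\}$. Its kernel is therefore spanned by $e_+$, $e_-$ and $F(z_*(0))$. The vectors $M^j\zeta(0)$, $j\in\mathbb Z$, are bounded modulo $F(z_*(0))$, so $\zeta(0)$ has no component along $e_\pm$. This proves the Claim.

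\smallskip
We now show that $w(t)=\dist(z(t),\gamma)+e^{\eps t/2}$ decays exponentially. If not, take $t_k$ as in \eqref{slow} and put $d_k=w(t_k)\to0$. Taking $s=k$ in \eqref{slow} gives $e^{\eps t_k}\le4e^{-\eps k}d_k^2$. Let $z_k$ be a solution on $\gamma$ such that $z_k(0)$ is nearest to $z(t_k)$, and let
$$\zeta_k(s)=\frac{z(t_k+s)-z_k(s)}{d_k}.$$
By \eqref{pert} and Gronwall's inequality, along a subsequence $z_k\to z_*$ and $\zeta_k\to\zeta$ locally uniformly. Here $\zeta'=DF(z_*)\zeta$, $|\zeta(0)|=1$ and $\zeta(0)\perp F(z_*(0))$. By \eqref{slow}, $\dist(\zeta(s),\R F(z_*(s)))\le2$ for all $s$. Moreover $H(z(t_k))-H(z_k(0))=o(d_k^2)$, and Taylor's formula gives the remaining hypotheses of the Claim. Hence $\zeta(0)=0$, a contradiction.

After decreasing $\eps$, we thus have $\dist(z(t),\gamma)=O(e^{\eps t})$. If $\gamma$ is a closed curve, fix a solution $z_*$ on it, and write the nearest point projection onto $\gamma$ as $z\mapsto z_*(\vartheta(z))$. The phase $\vartheta$ is smooth near $\gamma$ modulo the period, and $D\vartheta\cdot F=1$ on $\gamma$. So \eqref{pert} gives $\frac d{dt}\vartheta(z(t))=1+O(e^{\eps t})$, and $\vartheta(z(t))=t+t_*+O(e^{\eps t})$ for some $t_*$. Whether $\gamma$ is a curve or a point, we conclude that
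$$z(t)=z_*(t+t_*)+O(e^{\eps t}).$$
Since Delaunay profiles are bounded away from zero, this and Proposition \ref{asym} prove the theorem.
\hfill$\square$

\end{document}
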